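\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}

\begin{document}

\title[Rigid spaces with prescribed homotopy type]
{Smooth proper rigid spaces with\\ prescribed homotopy type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Let $k$ be a field that is complete for a nontrivial non-archimedean absolute value, for instance $\Q_p$ or ${\mathbb C}((T))$. A proper rigid analytic space $X$ over $k$ has an underlying Berkovich space $|X|$, whose topology records how $X$ degenerates. If $X$ is the generic fiber of a strictly semistable formal scheme, then $|X|$ retracts onto the dual complex of the special fiber \cite{ber}.

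Which homotopy types occur when $X$ is smooth? The standard algebraic examples give graphs, real tori, spheres and some of their quotients; see the survey \cite{payne}. Non-algebraic examples include Hopf and Kodaira surfaces \cite{vos, ueno}. We show that there is no restriction.

\begin{thm}\label{main.thm}
Let $\CC$ be a finite, connected simplicial complex of dimension $n$. There is a smooth, proper rigid analytic space $X$ over $k$, of dimension $6n+7$, such that $|X_K|$ is homotopy equivalent to $\CC$ for every complete extension $K/k$.
\end{thm}

The whole homotopy type is prescribed here: in all degrees, with no auxiliary factor and with no condition on the Euler characteristic. The characteristics of $k$ and of its residue field are arbitrary.

In some respects smooth, proper $p$-adic spaces behave like K\"ahler manifolds. For example, their Hodge--de~Rham spectral sequence degenerates \cite{scholze}. On the other hand, Petrov and Zavyalov recently showed that their \'etale cohomology need not be formal \cite{pz}. For compact complex manifolds, Taubes proved that the fundamental group can be any finitely presented group \cite{taubes}. Theorem \ref{main.thm} is a non-archimedean counterpart of this, with homotopy types in place of groups.

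The spaces $X$ come from integral affine manifolds by the construction of Mumford \cite{mum}; see also \cite{ks, mac}. For $X$ to be proper, the affine manifold has to be a union of finitely many, possibly unbounded, polyhedra as in Definition \ref{aff.defn}. Thus most of the work goes into the following.

\begin{thm}\label{aff.thm}
Let $\CC$ be a finite, connected simplicial complex of dimension $n$. There is an integral affine manifold $\tilde M$ of dimension $6n+6$ and a finite group $G$ acting on it such that
\begin{enumerate}
\item $\tilde M$ has a $G$-invariant polyhedral decomposition and
\item $\tilde M/G$ is homotopy equivalent to $\CC$.
\end{enumerate}
\end{thm}

We first build a contractible, 3-dimensional affine orbifold $F$ with many disjoint, contractible, open subsets $R_j$. Each $R_j$ is separated from the rest of $F$ by an irrational plane. Unions of products of copies of $F$ and of the $R_j$ have arbitrary homotopy types. The key point is that these unions still have polyhedral decompositions.

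Several ingredients are classical. The $R_j$ are integral, non-Lorentzian variants of the spacetimes of Margulis \cite{mar}. They are cut out by the crooked planes of Drumm \cite{drumm} and compactified by a projective surface, as in \cite{cg}. We connect them by round handles \cite{asimov}. The affine structure of these handles is of the kind that underlies the Inoue--Hirzebruch surfaces and their generalizations \cite{inoue, sankaran}. Orbifold points were used to control fundamental groups in \cite{pp}. We remove them by the Godeaux--Serre method \cite{serre}.

\begin{say}[Open problems]\label{open.say}
The construction leaves three natural questions.
\medskip

(\ref{open.say}.1) Which homotopy types occur if $X$ is projective, or has a formal model with projective special fiber? Our method produces no polarization. See \cite{pz} for a related question on formality.
\medskip

(\ref{open.say}.2) The topological dimension of $|X|$ is at most $\dim X$, so $6n+7$ cannot be lowered below $n$ in Theorem \ref{main.thm}. What is the optimal bound?
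\medskip

(\ref{open.say}.3) Can one prescribe the dual complex of a proper, strictly semistable formal scheme up to PL-homeomorphism?
\end{say}

\section{Integral affine manifolds}

\begin{defn}[Polyhedral decompositions]\label{aff.defn}
An {\it integral affine manifold} of dimension $r$ is a Hausdorff manifold $M$, possibly disconnected, with an atlas whose transition maps are locally in $\Aff_r:=\GL_r(\Z)\ltimes \Z^r$.

A {\it polyhedron} is a nonempty intersection of finitely many closed, rational half spaces of $\R^r$ that contains no line. It may be unbounded.

A {\it polyhedral decomposition} of a closed subset $A\subset M$ is a {\em finite} collection of closed subsets of $A$, called {\it cells}, such that
\begin{enumerate}
\item each cell is identified with a polyhedron by a homeomorphism that is locally the restriction of a chart,
\item the faces of a cell are cells and
\item $A$ is the disjoint union of the relative interiors of the cells.
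\end{enumerate}
These relative interiors are called {\it open cells}.
\end{defn}

\begin{say}[Compactifications]\label{comp.say}
We view $\R^r$ as the part $(t>0)$ of the closed hemisphere
$$
S^r_+:=\bigl\{(p,t)\in (\R^r\times \R)\setminus\{0\}: t\geq 0\bigr\}/\R_{>0},
$$
via $p\mapsto (p,1)$. The action of $\Aff_r$ extends to $S^r_+$. A {\it rational polytope} in $S^r_+$ is the image of a rational polyhedral cone that contains no line.

Let $\bar M$ be a compact Hausdorff space with charts in $S^r_+$ and transition maps locally in $\Aff_r$. Then $M:=(t>0)\subset \bar M$ is an integral affine manifold. A closed subset of $\bar M$ is {\it polyhedral} if it is locally a finite union of rational polytopes.

Cover $\bar M$ by finitely many rational polytopes and triangulate them one after the other. We get a triangulation of $\bar M$ by rational simplices. It can be chosen arbitrarily fine, and so that finitely many given polyhedral subsets are subcomplexes. If a finite group acts on $\bar M$, the common refinement of the translates of a fine triangulation is an invariant decomposition into rational polytopes. Intersecting with $M$ gives an invariant polyhedral decomposition of $M$.
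\end{say}

\section{Construction of the building block}

In this section $r=3$ and the homogeneous coordinates on $S^3_+$ are $(x,y,z,t)$.

\begin{say}[Crooked half spaces]\label{crooked.say}
Consider the following elements of $\Aff_3$, of order 2 and 3.
$$
\sigma(x,y,z,t):=(x,\ 6x-y-8t,\ 5x-z+2t,\ t),\qquad
\rho(x,y,z,t):=(z,x,y,t).
$$
Together with $t$, the linear forms
$$
a:=13x-y-4z,\quad b:=-7x-2y+3z-11t,\quad c:=4x-2y+3z-11t
$$
are coordinates on $\R^4$. They satisfy $a\circ\sigma=-a$, $b\circ \sigma=-c$ and $c\circ\sigma=-b$. Define $H\subset S^3_+$ by
$$
H:=(a\geq 0,\ b\geq 0)\cup (a\leq 0,\ c\geq 0).
$$
Then $\sigma H=(a\geq 0,\ b\leq 0)\cup (a\leq 0,\ c\leq 0)$. Thus $H$ and $\sigma H$ cover $S^3_+$, and they meet along their common frontier, the crooked plane
$$
W:=(a\geq 0,\ b=0)\cup(a=0,\ bc\leq 0)\cup (a\leq 0,\ c=0).
$$
For $i\in \Z/3$ set $H_i:=\rho^iH$, $W_i:=\rho^iW$ and $\sigma_i:=\rho^i\sigma\rho^{-i}$.
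\end{say}

\begin{lem}\label{disj.lem}
The subsets $H_0,H_1,H_2$ of $S^3_+$ are pairwise disjoint.
\end{lem}

Proof. By symmetry it is enough to consider $H_0$ and $H_1$. The latter is defined in the same way as $H$, using the forms
$$
a':=-4x+13y-z,\quad b':=3x-7y-2z-11t,\quad c':=3x+4y-2z-11t.
$$
We have the identities
$$
\begin{array}{rcl}
10a+17b+5a'+3b'&=&-220\,t,\\
a+5b-a'+6c'&=&-121\,t,\\
-13a+34c+36a'+59b'&=&-1023\,t,\\
-21a+5c-19a'+59c'&=&-704\,t.
\end{array}
$$
At a point of $H_0\cap H_1$, one of these has four nonnegative terms on the left. Hence $t=a=a'=0$, and $b=0$ or $c=0$. In the hyperplane $(t=0)$, the lines $(a=b=0)$ and $(a=c=0)$ are spanned by $(1,1,3)$ and $(1,5,2)$. The values of $a'$ on these vectors are $6$ and $59$, so there is no such point. \qed

\begin{say}[Orbifolds attached to graphs]\label{graph.say}
Set $D:=\cap_i\, \sigma_iH_i$. By Lemma \ref{disj.lem}, it is bounded by the disjoint walls $W_0,W_1,W_2$ and it agrees with $\sigma_iH_i$ near $W_i$.

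Let $\Gamma$ be a finite, connected graph without loops. Assume that its edges are colored by $\Z/3$ and that the edges at any vertex have different colors. Take a copy $D_v$ of $D$ for each vertex $v$, and glue as follows for every $v$ and $i$.
\begin{enumerate}
\item If an edge of color $i$ joins $v$ to $w$, identify $p\in W_i\subset D_v$ with $\sigma_i(p)\in W_i\subset D_w$.
\item If $v$ has no edge of color $i$, identify $p\in W_i\subset D_v$ with $\sigma_i(p)\in W_i\subset D_v$.
\end{enumerate}
The result is a compact orbifold $\bar R(\Gamma)$. Locally it is an open subset of $S^3_+$ or of $S^3_+/\langle\sigma_i\rangle$. Let $R(\Gamma)$ denote its part $(t>0)$.

The sets $W_i\cap \R^3$, $H_i\cap \R^3$ and $(W_i\cap \R^3)/\langle\sigma_i\rangle$ are cones, hence contractible. So $H_i\cap\R^3$ deformation retracts to $W_i\cap \R^3$, and $\R^3$ deformation retracts to $D\cap \R^3$. Thus $D\cap \R^3$ is contractible, and it remains so after the foldings (2). In (1) these pieces are glued along disjoint, contractible walls. Therefore
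$$
R(\Gamma)\ \mbox{ is homotopy equivalent to }\ \Gamma.
\eqno{(\ref{graph.say}.3)}
$$
\end{say}

\begin{say}[The model of a handle]\label{model.say}
Set $\eta:=\sigma\rho$ and $\epsilon:=\eta^3=\sigma_0\sigma_1\sigma_2$. The linear part of $\eta$ is $\eta_0(x,y,z)=(z,\ 6z-x,\ 5z-y)$. Its characteristic polynomial is
$$
f(\lambda)=\lambda^3-5\lambda^2+6\lambda-1,
$$
with roots $\lambda_1\approx 3.247$, $\lambda_2\approx 1.555$, $\lambda_3\approx 0.198$ and eigenvectors
$$
e_i:=(1,\ 5\lambda_i-\lambda_i^2,\ \lambda_i).
$$
Since $f(1)=1$, the map $\eta$ has a unique fixed point in $\R^3$ and this point lies in $\Z^3$. Take it as the origin. Let $u_1,u_2,u_3$ be the coordinates in the basis $e_1,e_2,e_3$, extended to linear forms on $\R^4$.

On $(u_2>0)\subset S^3_+$ we normalize by $u_2=1$. Since $\lambda_1>\lambda_2>1>\lambda_3>0$, there are $\kappa>1$ and $\alpha,\beta>0$ such that
$$
\epsilon(u_1,u_3,t)=\bigl(\kappa u_1,\ \kappa^{-\alpha}u_3,\ \kappa^{-\beta}t\bigr).
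$$
So $\langle\epsilon\rangle$ acts freely and properly where $u_1\neq 0$, and also where $(u_3,t)\neq (0,0)$. Set
$$
\Omega^{\pm}:=(u_2>0,\ \pm u_1>0)/\langle\epsilon\rangle
\qtq{and}
\Omega^0:=\bigl(u_2>0,\ (u_3,t)\neq (0,0)\bigr)/\langle\epsilon\rangle.
$$
The $\epsilon$-invariant function
$$
\nu:=|u_1|\cdot\bigl(|u_3|^{1/\alpha}+t^{1/\beta}\bigr)
$$
is proper on each of these three spaces. Its zero set in $\Omega^{\pm}$ is a circle $\gamma^{\pm}\subset (t=0)$, and its zero set in $\Omega^0$ is the annulus $(u_1=0)$. Note that
$$
\Omega^0\setminus(u_1=0)=(\Omega^+\setminus\gamma^+)\amalg(\Omega^-\setminus\gamma^-).
\eqno{(\ref{model.say}.1)}
$$
Since $f(2)=-1$, the matrix $2-\eta_0$ is in $\GL_3(\Z)$. It commutes with $\epsilon$, changes the sign of $u_1$ and preserves the sign of $u_2$. Hence it gives an isomorphism
$$
(\Omega^+,\gamma^+)\cong(\Omega^-,\gamma^-).
\eqno{(\ref{model.say}.2)}
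$$
We call a circle $\gamma\subset \bar R(\Gamma)$ an {\it attaching circle} if the germ of $\bar R(\Gamma)$ along $\gamma$ is isomorphic to the germ of $\Omega^+$ along $\gamma^+$.
\end{say}

\begin{lem}\label{circle.lem}
Let $\Gamma$ be as in Paragraph \ref{graph.say}.
\begin{enumerate}
\item If $\Gamma$ is a point, then $\bar R(\Gamma)$ contains an attaching circle.
\item Assume that $v$ and $w$ are joined by two edges, of colors $0$ and $1$, and that $v$ has no edge of color $2$. Then there is an attaching circle in the image of $D_v\cup D_w$. Pushed into $R(\Gamma)$, it corresponds under (\ref{graph.say}.3) to the cycle formed by these two edges.
\end{enumerate}
\end{lem}

Proof. Consider the arc $L:=\{(e_1+\theta e_2,\,0): 0<\theta<\infty\}\subset S^3_+$. Then $\gamma^+=L/\langle\epsilon\rangle$, and $\eta$ acts on $L$ by $\theta\mapsto \theta\lambda_2/\lambda_1$. Rounded to two decimals, our forms have the following values.
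$$
\begin{array}{c|rrrrr}
 & a & b & c & a' & b'\\ \hline
(e_1,0) & -5.68 & -8.64 & 2.36 & 66.75 & -43.34\\
(e_2,0) & 1.42 & -13.05 & -2.05 & 64.08 & -37.61
\end{array}
$$
Since $a'>0>b'$ on $L$, the arc misses $H_1$. The form $b$ is negative on $L$. The form $c$ changes sign at some $\theta_0\approx 1.15$, and $a$ changes sign later, at $\theta\approx 3.99$. Thus
$$
L\cap H_0=(\theta\leq \theta_0)\qtq{and} L\cap \sigma H_0=(\theta\geq \theta_0).
$$
Since $H_2=\eta^{-1}\sigma H_0$ and $\sigma_2H_2=\eta^{-1}H_0$, we conclude that
$$
I:=L\cap D=(\theta_0\leq \theta\leq \theta_0\lambda_1/\lambda_2).
$$
This is a fundamental interval for $\eta$. It runs from $\eta^{-1}q\in W_2$ to $q\in W_0$, where $q$ is the point $\theta=\theta_0$. As $a(q)\neq 0$, the point $q$ is not fixed by $\sigma$.

The interval $I_i:=\rho^iI\subset D$ runs from $W_{i-1}$ to $W_i$. The three intervals are disjoint, because $y>\max\{x,z\}$ on $L$. Since $\sigma q=\rho\eta^{-1}q$, the involution $\sigma_i$ sends the end point of $I_i$ to the initial point of $I_{i+1}$.

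In case (1) take $I_0,I_1,I_2$ in the only copy of $D$. In case (2) take $I_0,I_2\subset D_v$ and $I_1\subset D_w$. In both cases they join up to an embedded circle $\gamma$ that avoids the orbifold points. Continuing a chart along $\gamma$ maps the three intervals to
$$
I_0=I,\qquad \sigma_0I_1=\eta I,\qquad \sigma_0\sigma_1I_2=\eta^2I,
$$
and the holonomy is $\sigma_0\sigma_1\sigma_2=\epsilon$. We get a local isomorphism from a neighborhood of $\gamma$ to $\Omega^+$ that maps $\gamma$ bijectively onto $\gamma^+$. It is injective on a smaller neighborhood, so $\gamma$ is an attaching circle.

In case (2), $\gamma$ crosses the walls of the two edges once each and the walls of no other edges. This gives its homotopy class. \qed

\begin{say}[The block $F$]\label{block.say}
Fix $N\geq 1$. Start with a path with vertices $o_0,\dots,o_N$, whose edges are colored alternately by $0$ and $1$. For each $j$ add vertices $v_j,w_j$. Join them by two edges of colors $0$ and $1$, and join $w_j$ to $o_j$ by an edge of color $2$. Call this graph $\Gamma'$ and set $\bar R':=\bar R(\Gamma')$. Let $\bar R_0,\dots,\bar R_N$ be copies of $\bar R(\mathrm{point})$. Lemma \ref{circle.lem} gives attaching circles $\gamma_j\subset \bar R_j$ and disjoint attaching circles $\gamma'_j\subset \bar R'$.

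Choose a small $\delta>0$. Identify a neighborhood of $\gamma_j$ with $(\nu\leq\delta)\subset \Omega^+$. Using (\ref{model.say}.2), identify a neighborhood of $\gamma'_j$ with $(\nu\leq\delta)\subset \Omega^-$. Now remove $\gamma_j$ and $\gamma'_j$, and glue in a copy $\bar V_j$ of $(\nu<\delta)\subset \Omega^0$ by (\ref{model.say}.1). Doing this for every $j$, we get an orbifold $\bar F$. It is compact and Hausdorff, since it is also obtained by gluing compact pieces along the hypersurfaces $(\nu=\delta/2)$.

We drop the bars to denote the parts $(t>0)$. The removed circles lie in $(t=0)$. Hence $R',R_0,\dots,R_N$ are disjoint, open subsets of $F$. Their complement is the union of the annuli $(u_1=0)\subset V_j$.

The linear part of $\sigma_i$ is nontrivial modulo 3. So the bases of the local system of integral tangent vectors modulo 3 form a manifold cover of $\bar F$, with group $G_0:=\GL_3({\mathbb F}_3)$. This cover is a compact space as in Paragraph \ref{comp.say}. Its part $(t>0)$ is an integral affine manifold $\tilde F$ such that $F=\tilde F/G_0$. By a polyhedral decomposition of $F$ we mean a $G_0$-invariant polyhedral decomposition of $\tilde F$. We use the same convention for $F\times[1,\infty)$ and, with the group $G_0^m$, for subsets of $F^m$.
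\end{say}

\begin{prop}\label{block.prop}
Let $R_0,\dots,R_N\subset F$ be as in Paragraph \ref{block.say}. Then
\begin{enumerate}
\item the topological spaces $F,R_0,\dots,R_N$ are contractible,
\item there is a continuous function $h:F\to[1,\infty]$ that is finite exactly on $\cup_jR_j$ and
\item for a suitable such $h$, there is a polyhedral decomposition of $F\times[1,\infty)$ in which $F\times\{1\}$ and all the sets
$$
\{(p,d): p\in R_j,\ h(p)<d\},\qquad \{(p,d): p\in R_j,\ h(p)=d\}
$$
are unions of open cells.
\end{enumerate}
\end{prop}

Proof. The $R_j$ are contractible by (\ref{graph.say}.3). The space $V_j$ is the product of an open annulus with an interval, and its two halves are $V_j\cap R_j$ and $V_j\cap R'$. Up to homotopy, $F$ is thus obtained from $R'$ by attaching a disc along each $\gamma'_j$. By (\ref{circle.lem}.2), this is the graph $\Gamma'$ with its $N+1$ cycles of length two filled in, which is contractible. This proves (1).

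Next we work in the coordinates of Paragraph \ref{model.say}. Choose a function $s\geq 0$ on the cone $(u_2>0,\ u_1\neq 0)\subset \R^3$ that is $\epsilon$-invariant, homogeneous of degree 1, rational piecewise linear and positive along $(u_3=0)$. To get one, triangulate a neighborhood of $\gamma^{\pm}$ in the annulus $(t=0)\subset \Omega^\pm$ by rational simplices, prescribe rational values on generators of the rays, and extend linearly on each cone and by 0 elsewhere. We take the support of $s$ close to $\gamma^\pm$ and multiply $s$ by a small rational number. Then the closure of $(0<t\leq s)$ in $\Omega^{\pm}$ is a polyhedral neighborhood of $\gamma^\pm$, contained in $(\nu\leq\delta/2)$.

On $\Omega^{\pm}$ we have $s/t\to\infty$ as $\nu\to 0$. So, normalizing from now on by $t=1$, we can extend $s$ continuously by setting $s=\infty$ on $(u_1=0)$. Put
$$
E_j:=(s\geq 1)\subset V_j,\qquad E:=\cup_jE_j,\qquad \Sigma:=(s=1)\subset E.
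$$
Then $E$ is closed in $F$, its frontier is $\Sigma$, and both have polyhedral closures in $\bar F$. For $d\geq 1$, the homothety $p\mapsto dp$ commutes with $\epsilon$ and maps $E$ homeomorphically onto $(s\geq d)\subset E$. Define
$$
h:=1\ \mbox{ on } R_j\setminus E,\qquad h:=s\ \mbox{ on } R_j\cap E,\qquad h:=\infty\ \mbox{ elsewhere.}
$$
This function satisfies (2).

By Paragraph \ref{comp.say}, $F$ has a polyhedral decomposition in which $E$ and $\Sigma$ are unions of cells. From its cells $P$ we form the following subsets of $F\times[1,\infty)$.
$$
\begin{array}{lll}
\mathrm{(a)} & P\times\{1\} & \mbox{for every } P,\\
\mathrm{(b)} & P\times[1,\infty) & \mbox{for } P\subset (F\setminus E)\cup\Sigma,\\
\mathrm{(c)} & \{(d'p,d): p\in P,\ 1\leq d'\leq d\} & \mbox{for } P\subset \Sigma,\\
\mathrm{(d)} & \{(dp,d): p\in P,\ d\geq 1\} & \mbox{for } P\subset E.
\end{array}
$$
The sets (c) fill up the closed subset $\{(p,d):p\in E,\ s(p)\leq d\}$, and the sets (d) fill up $\{(p,d):p\in E,\ s(p)\geq d\}$. In both cases the given parametrization is a homeomorphism.

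All of these sets are polyhedra. For (c), note that $s$ is homogeneous and equals 1 on $P$, so $P$ lies in a rational affine plane that misses the origin. Their faces are again on the list, and their relative interiors partition $F\times[1,\infty)$. So they form a polyhedral decomposition.

On each open cell one of the relations $h<d$, $h=d$, $h>d$ holds throughout. In the first two cases the open cell is connected, so it lies over a single $R_j$. This proves (3). \qed

\section{Construction of affine manifolds}

A {\it box} in $F^m$ is a product of $m$ factors, each of which is $F$ or one of the $R_j$. A union of boxes is open in $F^m$, but its frontier is made of irrational hyperplanes. Thus it does not inherit a polyhedral decomposition from $F^m$. We get one from $F^m\times[1,\infty)$ instead.

\begin{prop}\label{box.prop}
Every union of boxes $M\subset F^m$ has a polyhedral decomposition.
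\end{prop}

Proof. For $p=(p_1,\dots,p_m)\in F^m$ and $d\geq 1$ define a box $B_d(p)$ as follows. Its $i$th factor is $R_j$ if $p_i\in R_j$ and $h(p_i)\leq d$, and it is $F$ if $h(p_i)>d$. These boxes contain $p$ and they decrease as $d$ grows. For $d\gg 1$ we get the smallest box containing $p$. Hence
$$
\varphi(p):=\inf\{d\geq 1: B_d(p)\subset M\}\in[1,\infty]
$$
is finite iff $p\in M$, and then the infimum is attained.

If $d$ is different from all the $h(p_i)$, then $B_d(p')=B_d(p)$ for all $p'$ near $p$, by (\ref{block.prop}.2). Applying this to values of $d$ just below and just above $\varphi(p)$ shows that $\varphi:F^m\to[1,\infty]$ is continuous. Therefore the graph
$$
M^*:=\{(p,\varphi(p)):p\in M\}
$$
is closed in $F^m\times[1,\infty)$, and the projection $M^*\to M$ is a homeomorphism.

Now view $F^m\times[1,\infty)$ as the fiber product over $[1,\infty)$ of $m$ copies of $F\times[1,\infty)$. By (\ref{block.prop}.3) it has a polyhedral decomposition whose open cells are the nonempty sets
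$$
\{(p,d): (p_i,d)\in Q_i \mbox{ for } i=1,\dots,m\},
$$
where the $Q_i$ are open cells of $F\times[1,\infty)$.

Define $B^-_d(p)$ in the same way as $B_d(p)$, but use the factor $F$ also when $h(p_i)=d$. For $d>1$ it equals $B_{d'}(p)$ for $d'$ slightly smaller than $d$. Thus $(p,d)\in M^*$ iff
$$
B_d(p)\subset M\qtq{and either} d=1\ \mbox{ or }\ B^-_d(p)\not\subset M.
$$
By (\ref{block.prop}.3), the boxes $B_d(p)$, $B^-_d(p)$ and the condition $d=1$ are constant on each open cell. So $M^*$ is a union of open cells. Being closed, it is a union of cells.

On each of these cells the projection to $M$ is an injective, rational affine map. Its image is thus a polyhedron, and it is closed in $M$. These images form a polyhedral decomposition of $M$. \qed

\begin{say}[Proof of Theorem \ref{aff.thm}]
Replace $\CC$ by its barycentric subdivision and number its vertices by $1,\dots,N$. Each vertex $v$ has a type $\tau(v)\in\{0,\dots,n\}$, and the vertices of a simplex have different types. For a simplex $A$, let $A(l)$ be its vertex of type $l$. If there is none, set $A(l):=0$.

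Let $F$ be as in Paragraph \ref{block.say}. For $1\leq v\leq N$ consider the open subsets of $F^2$
$$
U_0:=F\times R_0,\qquad U_v:=U_0\cup(R_v\times F),\qquad T_v:=R_v\times R_1\subset U_v.
$$
They are contractible by (\ref{block.prop}.1). For $U_v$, note that its two contractible pieces meet in $R_v\times R_0$. If $0\leq w\leq N$ and $w\neq v$, then
$$
U_v\cap U_w=U_0\qtq{and} T_v\cap U_w=\emptyset.
\eqno{(*)}
$$

For a simplex $A$ and a vertex $v\in A$, let $M_{A,v}\subset F^{2n+2}$ be the product $\prod_{l=0}^nU_{A(l)}$, with the factor $U_v$ replaced by $T_v$. Set
$$
M_A:=\cup_{v\in A}M_{A,v}\qtq{and} M:=\cup_AM_A.
$$
For fixed $A$, every intersection of some of the $M_{A,v}$ is a product of nonempty, contractible spaces. So $M_A$ is contractible by the nerve theorem. By $(*)$ we have $M_A\cap M_B=M_{A\cap B}$, where $M_\emptyset:=\emptyset$.

Thus the cover of $M$ by the $M_A$ and the cover of $\CC$ by its closed simplices have the same nerve, and in both covers all nonempty intersections are contractible. Hence $M$ is homotopy equivalent to $\CC$.

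Let $\tilde M\subset \tilde F^{2n+2}$ be the preimage of $M$ and set $G:=G_0^{2n+2}$. Then $\tilde M/G=M$. Since $M$ is a union of boxes, $\tilde M$ has a $G$-invariant polyhedral decomposition by Proposition \ref{box.prop}. \qed
\end{say}

\section{Construction of rigid spaces}

Let $\OO\subset k$ be the valuation ring and fix $\pi\in \OO$ with $0<|\pi|<1$. The next two lemmas are the standard toroidal constructions. We spell them out since our cells are unbounded and we need to keep track of the group.

\begin{lem}\label{subdiv.lem}
Let $M$ be an integral affine manifold with a polyhedral decomposition that is invariant under a finite group $G$. After multiplying all charts by a positive integer, there is a $G$-invariant subdivision each of whose cells is, in a suitable chart, of the form
$$
\bigl\{x\in\R^r:\ x_1,\dots,x_{j}\geq 0,\quad x_1+\dots+x_i\leq 1,\quad x_{j+1}=\dots=x_r=0\bigr\}
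\eqno{(\ref{subdiv.lem}.1)}
$$
for some $0\leq i\leq j\leq r$.
\end{lem}

Proof. To a cell $P$ attach the closed cone over $P\times\{1\}$ in $\R^r\times\R$, with its lattice and its height function $t$. The faces of these cones are related by lattice isomorphisms, coming from the inclusions of cells and from $G$.

Subdivide barycentrically, the barycenter of a cone being the sum of the primitive generators of its rays. This is compatible with all the isomorphisms. The rays of a new cone come from old cones of different dimensions, so no two of them get identified. Hence, identifying along all the isomorphisms, we obtain a finite conical polyhedral complex with an integral structure. Its subdivisions pull back to $G$-invariant polyhedral decompositions of $M$.

By \cite[Ch.~II, Thm.~11*]{kkms}, such a complex has a subdivision into cones that are generated by part of a lattice basis. Each of these cones is a product, compatibly with the lattice, of a cone in $(t=0)$ and a cone whose rays have positive height. The slices $(t=1)$ of the latter cones form a compact, rational polyhedral complex.

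By \cite[Ch.~III, Thm.~4.1]{kkms}, a compact, rational polyhedral complex has a triangulation by unimodular lattice simplices after dilating by a suitable positive integer. This gives a subdivision of each product, and the factors in $(t=0)$ are not affected. The resulting cells have the form (\ref{subdiv.lem}.1). \qed

\begin{lem}\label{mumford.lem}
Let $M$ and $G$ be as in Lemma \ref{subdiv.lem} and set $r:=\dim M$. There is a proper, strictly semistable formal $\OO$-scheme $\mathfrak X$ of relative dimension $r$, with a $G$-action, such that the dual complex of its special fiber is a $G$-equivariant deformation retract of $M$.
\end{lem}

Proof. Use the decomposition given by Lemma \ref{subdiv.lem}. For a cell $P$, let $S_P$ be the monoid of germs along $P$ of integral affine functions that are nonnegative on $P$. Write $\chi^g$ for the element of $\OO[S_P]$ given by $g\in S_P$. Let $\mathfrak U_P$ be the formal spectrum of the $\pi$-adic completion of $\OO[S_P]/(\chi^1-\pi)$, where $1$ is the constant function. For the cell (\ref{subdiv.lem}.1) this is
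$$
\mathfrak U_P=\operatorname{Spf}\ \OO\langle z_0,\dots,z_j,z_{j+1}^{\pm1},\dots,z_r^{\pm1}\rangle/(z_0\cdots z_i-\pi),
$$
where $z_0=\chi^{1-x_1-\dots-x_i}$ and $z_l=\chi^{x_l}$ for $l\geq 1$.

The special fiber of $\mathfrak U_P$ is a disjoint union of tori, one for each nonempty face of $P$. For a face $Q\subset P$, the natural map $\mathfrak U_Q\to \mathfrak U_P$ is an open immersion. Its image consists of the tori that correspond to the faces of $Q$. So we can glue each pair $\mathfrak U_P,\mathfrak U_{P'}$ along the union of the $\mathfrak U_Q$, where $Q$ runs through their common faces. We get a quasi-compact, strictly semistable formal scheme $\mathfrak X$. The construction is canonical, hence $G$ acts on $\mathfrak X$.

The irreducible components of the special fiber correspond to the vertices $v$ of the decomposition. The component of $v$ is the toric variety whose fan consists of the tangent cones at $v$ of the cells containing $v$. This fan is complete since $M$ is a manifold. Thus the special fiber is a finite union of proper, closed subschemes. It is therefore proper, and so is $\mathfrak X$.

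The connected components of the intersections of irreducible components correspond to the bounded cells. So the dual complex is the union of the bounded cells. The homotopies that scale the coordinates $x_{i+1},\dots,x_j$ of (\ref{subdiv.lem}.1) to 0 are compatible with faces and with $G$. They retract $M$ onto this union. \qed

\begin{say}[Godeaux--Serre curves]\label{gs.say}
For every nontrivial finite group $G$ there is a smooth, projective curve $C$ over $\OO$, with geometrically connected fibers, on which $G$ acts freely.

Indeed, let $G$ act on the projective space of the sum of two copies of its regular representation. On the special fiber, the locus where the action is not free has codimension $\geq 2$. By Bertini's theorem applied to the quotient, there is a smooth complete intersection curve that is cut out by invariant forms and avoids this locus \cite[\S 20]{serre}. If the residue field is finite, use the Bertini theorem of \cite{poonen}. Invariant forms are linear combinations of orbit sums of monomials, so they lift to invariant forms over $\OO$. The lifts cut out $C$.
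\end{say}

\begin{say}[Proof of Theorem \ref{main.thm}]
Take $\tilde M$ and $G$ from Theorem \ref{aff.thm}. Let $\mathfrak X$ be the formal scheme given by Lemma \ref{mumford.lem}, and let $\hat C$ be the $\pi$-adic completion of the curve in Paragraph \ref{gs.say}. Set
$$
\mathfrak Y:=\mathfrak X\times_{\OO}\hat C.
$$
This is a proper, strictly semistable formal scheme of relative dimension $6n+7$, and the diagonal action of $G$ on it is free. Its dual complex $\Delta$ is the same as that of $\mathfrak X$.

The generic fiber $Y$ of $\mathfrak Y$ is smooth. It is proper, as is the generic fiber of any proper formal scheme \cite[Cor.~4.4]{temkin}. The quotient of an analytic space by an \'etale equivalence relation with closed graph exists \cite[Thm.~1.2.2]{ct}. In particular we can form
$$
X:=Y/G.
$$
The map $Y\to X$ is finite, \'etale and surjective. Hence $X$ is smooth and proper, and $|X|=|Y|/G$. (Note that $G$ does not act freely on the topological space $|Y|$.)

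By \cite[Thm.~5.2]{ber}, there is a strong deformation retraction of $|Y|$ onto a copy of $\Delta$, and it commutes with the automorphisms of $\mathfrak Y$. Dividing by $G$ and using Lemma \ref{mumford.lem}, we get homotopy equivalences
$$
|X|=|Y|/G\ \simeq\ \Delta/G\ \simeq\ \tilde M/G\ \simeq\ \CC.
$$
The construction commutes with complete extensions $K/k$, and $\Delta$ does not change since the strata of the special fiber of $\mathfrak Y$ are geometrically irreducible. So the same argument applies to $|X_K|$. \qed
\end{say}

\end{document}
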